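# Smooth fit and free boundary regularity under convex gradient constraints in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Bellman equation of singular control of Brownian motion, with a convex running cost and a gradient constraint $Du\in K$. For the Euclidean ball in the plane, Soner and Shreve proved in 1989 that the solution and the free boundary are $C^2$. We prove this in every dimension and for every smooth positively curved $K$. We obtain the optimal regularity $C^{2,1}$, and an analytic free boundary for analytic data. We also prove $C^2$ regularity for every polytope in every dimension, including at all edges and corners. For arbitrary convex $K$ we identify the free boundary points at which the Hessian is continuous, and we show that continuity can fail.

## 1. Introduction

Let $n\ge2$, and let $K\subset\mathbb R^n$ be compact and convex with $0\in\operatorname{int}K$. Write $\gamma$ for its gauge, $\sigma$ for its support function, and $N(p)=\{\xi:\xi\cdot p=\sigma(\xi)\}$ for its normal cone at $p\in K$. We study
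$$\max\{\delta u-\Delta u-h,\ \gamma(Du)-1\}=0\quad\text{in }\mathbb R^n.\tag{1}$$
Throughout, we assume
$$\delta\ge0,\qquad h\in C^{2,1}_{\rm loc}(\mathbb R^n),\qquad D^2h>0,\qquad h(x)/|x|\to\infty\ \text{ as }|x|\to\infty .$$

A *solution* means a convex viscosity solution that is bounded below. For $\delta>0$, the value function of the discounted control problem is a solution (Section 6). For $\delta=0$, equation (1) is the ergodic problem, with the eigenvalue absorbed into $h$. See [FS, H2, PST] for existence. Any constant nondegenerate covariance reduces to (1) by a linear change of variables.

Every solution is $C^{1,1}$ (Lemma 2.1). The no-action region is $\Omega=\{Du\in\operatorname{int}K\}$, and $\partial\Omega$ is the free boundary.

### Previous results

The general theory of gradient constraints ends at $C^{1,1}$. See [Ev, Wi, HM] for uniformly convex constraints, and Safdari [Sa1, Sa2] for constraints that are neither smooth nor strictly convex. Elastic–plastic torsion shows that $C^{1,1}$ is optimal in that generality.

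For (1), the *principle of smooth fit* [BSW] predicts that $u\in C^2$. To my knowledge, the best previous results are the following.

- **The ball, $n=2$.** Soner and Shreve [SS1] proved that $u$ and $\partial\Omega$ are $C^{2,\alpha}$, and constructed the optimal reflected Brownian motion.
- **The ball, $n\ge3$.** Smooth fit was known for radial data [Kr, H1, H2]. For general data, Kruk [Kr] bypassed regularity by solving a modified Skorokhod problem that permits jumps along $\partial\Omega$. See also the discussion in [DF].
- **Flat constraints.** One direction of control was treated in [SS2], and coordinate directions, away from corners, in [WCM]. The polytopes arising from transaction costs have $C^{1,1}$ solutions [PST].
- **Corners.** For a box constraint and a related portfolio operator, Chen and Qian [CQ] recently proved $C^{2,\alpha}$ regularity away from corners, and at corners when $n=2$. Their argument does not cover corners in higher dimensions.

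### New results

**Theorem A.** *Suppose that $\partial K$ is $C^\infty$ with positive principal curvatures, for example a sphere. Let $u$ be a solution and $0<\alpha<1$.*

1. *$u\in C^{2,1}_{\rm loc}(\mathbb R^n)$. It is $C^{3,\alpha}$ up to $\partial\Omega$ from either side, and $D^3u$ jumps at every point of $\partial\Omega$.*
2. *$\partial\Omega$ is a $C^{2,\alpha}$ hypersurface transversal to $D\gamma(Du)$, and $Du:\partial\Omega\to\partial K$ is a diffeomorphism.*
3. *If $h\in C^{j,\alpha}_{\rm loc}$ with $j\ge3$, then $\partial\Omega\in C^{j,\alpha}$. If $h$ and $\partial K$ are analytic, so is $\partial\Omega$.*

Following [BS], call $K$ *reducible* if each $p_0\in\partial K$ has a neighbourhood $U$ in which
$$K\cap U=\Phi^{-1}(\mathcal C).$$
Here $\Phi:U\to\mathbb R^m$ is a $C^\infty$ submersion with $\Phi(p_0)=0$, and $\mathcal C$ is a closed convex cone containing no line. This class contains all polytopes, all bodies with $C^\infty$ boundary (flat pieces are allowed), and their products.

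**Theorem B.** *If $K$ is reducible, every solution belongs to $C^2(\mathbb R^n)$, and $Du:\overline\Omega\to K$ is a homeomorphism.*

For general $K$, define the set of *base points*
$$\Sigma=\{x:\ u(x)-u(y)<\sigma(x-y)\ \text{ for all }y\ne x\}.$$
These are the states from which no jump is optimal.

**Theorem C.** *Let $K$ be arbitrary and let $u$ be a solution.*

1. *$\Omega\subset\Sigma\subset\overline\Omega$, and $Du:\Sigma\to K$ is a bijection. If $Y$ is its inverse, then $\{Du=p\}=Y(p)+N(p)$.*
2. *At each point of $\Sigma$, the Hessian exists and is continuous relative to the set where it exists. At each point of $\overline\Omega\setminus\Sigma$, the function $\Delta u$ has no essential limit.*
3. *There is a strictly convex $K\subset\mathbb R^2$ for which, with $\delta=1$ and $h=|x|^2$, we have $\Sigma\ne\overline\Omega$. In particular $u\notin C^2$.*

Section 6 deduces that the optimal control is a classical reflection for every reducible $K$, and that convex ergodic solutions are unique up to a constant. All the proofs use convexity and constant coefficients. Theorem B does not give a Hölder modulus at corners.

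### Method

Theorems B and C use maximum principles in several variables, coupled through the convexity gap of $u$ itself (compare Korevaar [Ko]). A small Newtonian potential keeps the maxima away from the unknown free boundary.

For Theorem A we use an obstacle problem for a function $w$ of $Du$, as in [SS1]. Its right side involves $D^2u$ and has no evident sign. The key observation is that $\Delta^2w\le C$, and that this forces $\Delta\sqrt w\ge-C$. This one estimate gives both nondegeneracy and a Lipschitz free boundary.

## 2. The structure of solutions

Set $f=\delta u-h$, and let $\phi$ be the Legendre transform of $u$. Positive constants $c,C$ may depend on $u$ and the data. We often use the following consequence of the mean value inequality.

**(P)** If a continuous function $v$ has a local maximum at $x$, and $\Delta v\ge G$ in distributions near $x$ with $G$ continuous, then $G(x)\le0$.

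**Lemma 2.1.**

1. *$u\in C^{1,1}$, $Du(\mathbb R^n)=K$, and $0\le D^2u\le MI$, where $M=\max f$.*
2. *$\phi$ is continuous on $K$ and infinite outside $K$, and $u-\sigma$ is bounded.*
3. *$\Omega$ is bounded. In $\Omega$ we have $\Delta u=f$, $u\in W^{5,r}_{\rm loc}$ for all $r<\infty$, and $D^2u>0$. The map $Du:\Omega\to\operatorname{int}K$ is a diffeomorphism.*

*Proof.* By Alexandrov's theorem and the subsolution property, $Du\in K$ a.e. Thus all subgradients of $u$ lie in $K$, and
$$u(x)-u(y)\le\sigma(x-y).\tag{2}$$
In particular $\{f\ge0\}$ is compact. If $p\in\partial u(y)\cap\operatorname{int}K$, testing from below with the supporting plane gives $f(y)\ge0$.

Consider the set of $p\in\operatorname{int}K$ that are subgradients of $u$. It is relatively closed, by the compactness just noted. It is open, since for such $p$ the convex function $u-p\cdot x$ has a nonempty compact set of minimizers and so grows linearly. It is nonempty, since $u+\varepsilon|x|$ has a minimum. Hence it equals $\operatorname{int}K$.

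It follows that each $p\in K$ is a subgradient at a point of $\{f\ge0\}$. So $\phi$ is Lipschitz on $K$, which proves part 2.

For $0<\theta<1$ we use a variant of the extension formula of [H2]:
$$u_\theta(x)=\min_y\{u(y)+\theta\sigma(x-y)\}=\max_{p\in\theta K}\{p\cdot x-\phi(p)\}.$$
These functions converge locally uniformly to $u$ as $\theta\uparrow1$. At a minimizer $y$, the function $u$ has a subgradient in $\theta K$.

A test function touching $u_\theta$ from below at $x$ has gradient in $\theta K$. After translation and addition of a constant, it touches $u$ from below at $y$. Its Laplacian is therefore at most $f(y)$. So in any open set $O$, in the viscosity sense and hence in distributions,
$$\Delta u_\theta\le\sup\{f(y):y\text{ is a minimizer for some }x\in O\}.\tag{3}$$
Thus $\Delta u\le M$, and convexity gives part 1.

In $\Omega\subset\{f\ge0\}$ we have $\Delta u=f$, and interior regularity applies. For $e\ne0$, the function $u_{ee}\ge0$ satisfies $(\delta-\Delta)u_{ee}=h_{ee}>0$, so it cannot vanish. Part 3 follows. ∎

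Let $\mathcal D$ be the set, of full measure, where $Du$ is differentiable. On $\mathcal D$ put
$$A=D^2u,\qquad g=\Delta u-f.$$
Then $g\ge0$, and $g=0$ in $\Omega$. For points $x_1,\dots,x_j$ with mean $\bar x$, put
$$E_v(x_1,\dots,x_j)=\sum_i v(x_i)-jv(\bar x).$$
We have $E_u\ge0$, and $E_h\ge c\sum|x_i-\bar x|^2$ on bounded sets. If all $x_i\in\Omega$, then for a.e. small $z$,
$$\Delta_zE_u(x_1+z,\dots,x_j+z)\le(\delta E_u-E_h)(x_1+z,\dots,x_j+z).\tag{4}$$
This does not require $\bar x\in\Omega$, because $g\ge0$.

**Lemma 2.2.** *Theorem C(1) holds. Moreover, $x\in\Sigma$ if and only if $g$ has essential limit $0$ at $x$.*

*Proof.* Let $F(p)=\{Du=p\}$. This is a closed convex set on which $u$ is affine. The supporting plane inequality and (2) show that $F(p)+N(p)=F(p)$. They also show that equality holds in (2) exactly when $x,y\in F(p)$ and $x-y\in N(p)$ for some $p$. In particular $\Omega\subset\Sigma$.

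Given $x\in F(p)$, minimize the coercive function $u$ over all $y$ giving equality in (2). By subadditivity of $\sigma$, a minimizer is a base point. Hence
$$F(p)=(F(p)\cap\Sigma)+N(p).$$

Let $x_0\in\Sigma$, $x_k\to x_0$ and $\theta_k\uparrow1$. Let $y_k\in\Omega$ be minimizers for $u_{\theta_k}(x_k)$. Any limit point $y$ satisfies $u(x_0)=u(y)+\sigma(x_0-y)$, so $y_k\to x_0$. Thus $x_0\in\overline\Omega$, and (3) shows that $g$ has essential limit $0$ at $x_0$.

Finally, suppose $g$ has essential limit $0$ at distinct points $x_0,x_1\in F(p)$. The function $G(z)=E_u(x_0+z,x_1+z)\ge0$ vanishes at $0$. But for a.e. small $z$,
$$\Delta G\le g(x_0+z)+g(x_1+z)+\delta G-E_h(x_0+z,x_1+z)\le-c.$$
This contradicts (P) for $-G$. So each $F(p)$ contains exactly one such point, and it is its unique base point. ∎

## 3. The Hessian at base points

**Lemma 3.1.** *Given $\varepsilon,\omega>0$, there are a compact set $\Omega'\subset\Omega$ and $\rho\in C_c^1(\mathbb R^n)\cap C^\infty(\Omega)$ such that*
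$$|\rho|+|D\rho|\le\varepsilon,\qquad\Delta\rho\ge0\ \text{ in }\Omega,\qquad\Delta\rho=\omega\ \text{ in }\Omega\setminus\Omega'.$$

*Proof.* Take $\vartheta\in C_c^\infty(\Omega;[0,1])$ such that $\omega(1-\vartheta)1_\Omega$ is small in $L^{2n}$. Multiply the Newtonian potential of this function by a fixed cutoff equal to $1$ near $\overline\Omega$. Put $\Omega'=\operatorname{supp}\vartheta$. ∎

**Lemma 3.2.** *Given $x_0\in\Sigma$ and $\varepsilon,\ell>0$, there are $L>0$, $p'\in\operatorname{int}K$ and $\psi=L(u-p'\cdot x)+\mathrm{const}$ such that*
$$\psi(x_0)=0,\qquad\psi\ge-\varepsilon,\qquad\psi>\ell\ \text{ outside }B_\varepsilon(x_0).$$

*Proof.* Let $p_0=Du(x_0)$ and $v=u-u(x_0)-p_0\cdot(x-x_0)\ge0$. The zero set of $v$ is $x_0+N(p_0)$. On that set,
$$p_0\cdot(x-x_0)=\sigma(x-x_0)\ge c|x-x_0|.$$
Fix $L'>\ell/(c\varepsilon)$ and put $\psi=Lv+L'p_0\cdot(x-x_0)$, so that $p'=(1-L'/L)p_0$. For large $L$, compactness gives $\psi\ge-\varepsilon$ in $B_\varepsilon(x_0)$ and $\psi>\ell$ on its boundary. Convexity gives the bound outside. ∎

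**Proposition 3.3.** *If $x_0\in\Sigma$, then $x_0\in\mathcal D$, and $A(x)\to A(x_0)$ as $\mathcal D\ni x\to x_0$. Moreover $\operatorname{tr}A(x_0)=f(x_0)$, and $A(x_0)$ vanishes on $N(Du(x_0))$.*

*Proof.* Fix an orthonormal basis $(e_i)$, and let $m_i=\limsup_{\mathcal D\ni x\to x_0}u_{e_ie_i}(x)$. We claim that
$$\sum_i m_i\le f(x_0).\tag{5}$$

Fix $\varepsilon\in(0,1)$, and take $\psi$ from Lemma 3.2 with $\ell=nM+3n$. Take $\rho$ from Lemma 3.1 so small that $|\rho|\le\varepsilon$ and $p'+D\rho/L\in\operatorname{int}K$. Its parameter $\omega$ is fixed below. For $0<t<1$ and $k\ge1$, maximize over $(\mathbb R^n)^n$ the function
$$J=\sum_{i=1}^n\left[\frac{u(x_i+te_i)+u(x_i-te_i)-2u(x_i)}{t^2}-\psi(x_i)+\rho(x_i)\right]-kE_u(x_1,\dots,x_n).$$
The difference quotients lie in $[0,M]$ and $\psi$ is coercive, so a maximum exists. Comparison with $(x_0,\dots,x_0)$ gives $kE_u\le\ell$ and $\psi(x_i)\le\ell$ there. Hence $x_i\in B_\varepsilon(x_0)$.

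The first-order condition in $x_i$ is
$$\Big(\frac2{t^2}+L+k\Big)Du(x_i)=\frac{Du(x_i+te_i)+Du(x_i-te_i)}{t^2}+L\Big(p'+\frac{D\rho(x_i)}L\Big)+kDu(\bar x).$$
It expresses $Du(x_i)$ as a convex combination of points of $K$, one of which is interior. Therefore $x_i\in\Omega$.

Now translate all the $x_i$ by $z$. The Laplacian of each difference quotient of $u$ is at least the same difference quotient of $f$, hence at least $-C$. By (P) and (4),
$$\sum_i\Delta\rho(x_i)+ck\sum_i|x_i-\bar x|^2\le C+nLM+\delta\ell.$$
The right side is independent of $\rho$, $t$ and $k$. Choose $\omega$ larger than it. Then all $x_i\in\Omega'$.

Let $t\to0$ along a sequence for which the maximizers converge to points $x_i^k\in\Omega'$. Compare the maximum with $J(a_1,\dots,a_n)$ for arbitrary $a_i\in\mathcal D$. Then let each $a_i\to x_0$ along a sequence realizing $m_i$. This gives
$$\sum_i m_i\le\sum_iu_{e_ie_i}(x_i^k)+3n\varepsilon.$$
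As $k\to\infty$ along a subsequence, the $x_i^k$ tend to a common point $x^*\in\Omega'\cap\overline{B_\varepsilon(x_0)}$. Hence $\sum m_i\le f(x^*)+3n\varepsilon$. Letting $\varepsilon\to0$ proves (5).

Since $\Delta u\ge f$ on $\mathcal D$, (5) forces $u_{e_ie_i}\to m_i$ for each $i$. The basis was arbitrary, so $A$ has a limit at $x_0$, with trace $f(x_0)$. As $Du$ is Lipschitz, it is differentiable at $x_0$ with this derivative. The last assertion holds because $Du$ is constant on $x_0+N(Du(x_0))$. ∎

**Proof of Theorem C.** Parts 1 and 2 follow from Lemma 2.2, Proposition 3.3 and the fact that $g=0$ in $\Omega$.

For part 3, let $(a_j)$ be dense in the unit circle and put
$$\gamma(p)=|p|+\sum_{j\ge1}2^{-j}|a_j\cdot p|.$$
Then $K$ is strictly convex, and $N(p)$ spans $\mathbb R^2$ for a dense set of $p\in\partial K$. At these points $A(Y(p))=0$.

Suppose $\Sigma=\overline\Omega$. Then $Du:\overline\Omega\to K$ is a homeomorphism and $A$ is continuous on $\overline\Omega$. Hence $A=0$ on $\partial\Omega$. Both $u_{12}$ and $u_{11}-u_{22}$ solve $\Delta v=v$ in $\Omega$, so they vanish. Differentiating gives $D^3u=0$, and therefore $A=0$ in $\Omega$. This contradicts Lemma 2.1. ∎

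## 4. Proof of Theorem B

Fix $p_0\in\partial K$, with $U,\Phi,\mathcal C$ as in the definition of reducibility. Put
$$x_0=Y(p_0),\qquad A_0=A(x_0),\qquad T=\ker D\Phi(p_0).$$
For $p\in K\cap U$ we have $N(p)=D\Phi(p)^{\mathsf T}N_{\mathcal C}(\Phi(p))$, where $N_{\mathcal C}$ denotes the normal cone of $\mathcal C$. Since $\mathcal C$ contains no line, $N(p_0)$ spans $T^\perp$. So $A_0$ vanishes on $T^\perp$.

We will bound $D^2u$ from below by bounding tangential second derivatives of $\phi$ from above.

Given $\eta\in T$, choose $\Xi\in C_c^\infty(U;\mathbb R^n)$ with $D\Phi\,\Xi=0$ and $\Xi(p_0)=\eta$. Its flow $\Psi_t$ preserves $K$ and $\operatorname{int}K$. Let $\Theta=D\Xi\,\Xi$. For $x\in\Omega$ and $p=Du(x)$, define
$$\zeta=A(x)^{-1}\Xi(p),\qquad V(x)=\frac{d^2}{dt^2}\Big|_{t=0}\phi(\Psi_tp)=\zeta\cdot\Xi(p)+x\cdot\Theta(p).$$
For every smooth $G$,
$$\Delta[G(Du)]=DG\cdot Df+\operatorname{tr}(A\,D^2G\,A)\quad\text{is bounded in }\Omega.\tag{6}$$

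Freeze $\zeta$ at a point. Then $2\zeta\cdot\Xi(Du)-\zeta\cdot A\zeta+x\cdot\Theta(Du)$ touches $V$ from below at that point. Using (6), $\Delta A=\delta A-D^2h$, and $\zeta\cdot A\zeta\le C|\zeta|$ there, we obtain
$$\Delta V\ge c|\zeta|^2-C\quad\text{in }\Omega.\tag{7}$$

### A maximum principle for $V$

Call a continuous coercive function $b:\mathbb R^n\to\mathbb R$ a *barrier* if there are $\beta>0$, $\theta\in(0,1)$ and $C_b$ with the following property. At each $x$, the function $b$ is touched from above by some $\tilde b\in C^{1,1}$ such that

- $D\tilde b(x)\in\beta\,(Du(x)-\theta K)$;
- if $x\in\Omega$, then $\Delta\tilde b\le C_b$ a.e. near $x$.

For example, $u$ is a barrier.

**Lemma 4.1.** *Let $b$ be a barrier, let $\chi$ be smooth near $K$, and let $\varepsilon>0$. There is a function $\rho$ as in Lemma 3.1 such that $V-\chi(Du)-b+\rho$ attains its supremum over $\Omega$.*

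*Proof.* Take $\rho$ so small that also $\theta K+D\rho/\beta\subset\operatorname{int}K$. Constants in this proof may depend on $b$ and $\chi$, but not on $\rho$ or $t$.

For small $t>0$, put $\tilde u=u+\frac{t^2}2(b-\rho)$. Maximize
$$J(p,x^+,x^-)=\sum_\pm\big[x^\pm\cdot\Psi_{\pm t}p-\tilde u(x^\pm)\big]-2\phi(p)-t^2\chi(p)$$
over $K\times\mathbb R^n\times\mathbb R^n$. A maximum exists because $b$ is coercive. It remains a local maximum if $b$ is replaced near each $x^\pm$ by its touching function, and we do this when differentiating.

The first-order conditions in $x^\pm$ give
$$\Big(1+\frac{\beta t^2}2\Big)Du(x^\pm)\in\Psi_{\pm t}p+\frac{\beta t^2}2\operatorname{int}K.$$
Thus $x^\pm\in\Omega$ and $|Du(x^\pm)-p|\le Ct$. Set
$$r=|x^+-x^-|,\qquad\kappa=tr+t^2,\qquad\Gamma=\tfrac12\Big(\sum_\pm x^\pm\cdot\Psi_{\pm t}-t^2\chi\Big),\qquad x=D\Gamma(p).$$
Since $\Psi_{\pm t}=\mathrm{id}\pm t\Xi+O(t^2)$ in $C^2$,
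$$|D^2\Gamma|\le C\kappa\ \text{ on }K,\qquad\big|x-\tfrac12(x^++x^-)\big|\le C\kappa.$$
The point $p$ minimizes $\phi-\Gamma$ on $K$. By convexity $x\in\partial\phi(p)$, that is, $Du(x)=p$.

Let $p_z=Du(x+z)=p+O(|z|)$. Using $\phi(p_z)=(x+z)\cdot p_z-u(x+z)$, we find
$$\begin{aligned}J(p_z,x^++z,x^-+z)={}&2[\Gamma(p_z)-x\cdot p_z]+z\cdot(\Psi_tp_z+\Psi_{-t}p_z-2p_z)\\&+2u(x+z)-\sum_\pm\tilde u(x^\pm+z).\end{aligned}$$
The first line on the right is affine in $z$, up to an error of at most $C\kappa|z|^2$. Replace that error by $-C\kappa|z|^2$ and apply (P). Since $\Delta u\ge f$ a.e., with equality near $x^\pm$, we get
$$2f(x)-f(x^+)-f(x^-)+\frac{t^2}2\sum_\pm\Delta\rho(x^\pm)\le C\kappa.$$
By convexity, $E_u(x^+,x^-)\le r|Du(x^+)-Du(x^-)|\le Ctr$. Hence
$$2f(x)-f(x^+)-f(x^-)\ge(E_h-\delta E_u)(x^+,x^-)-C\kappa\ge cr^2-C\kappa.$$
As $C\kappa-cr^2\le C't^2$, it follows that $\sum_\pm\Delta\rho(x^\pm)\le C$. Choosing $\omega>C$ forces $x^\pm\in\Omega'$.

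Along a sequence $t\to0$, both $x^\pm$ converge to one point $x^*\in\Omega'$, because $Du$ is injective on $\Omega$. The inequality $x^\pm\cdot\Psi_{\pm t}p-u(x^\pm)\le\phi(\Psi_{\pm t}p)$ then gives
$$\limsup t^{-2}\max J\le(V-\chi(Du)-b+\rho)(x^*).$$
For any $a\in\Omega$, the choice $p=Du(a)$, $x^\pm=D\phi(\Psi_{\pm t}p)$ gives $t^{-2}J\to(V-\chi(Du)-b+\rho)(a)$. So $x^*$ is a maximum point. ∎

Taking $b=u$ and $\chi=0$ shows that $V$ is bounded above. It is bounded below because $\zeta\cdot\Xi\ge0$. Define
$$V^*=\limsup_{x\in\Omega,\ Du(x)\to p_0}V(x).$$

**Lemma 4.2.** *Suppose $x_j\in\mathcal D$, $x_j\to x\in F(p_0)$ and $A(x_j)\to\bar A$. Then*
$$e\cdot\bar Ae\ge2e\cdot\eta+x\cdot\Theta(p_0)-V^*\qquad\text{for all }e\in\mathbb R^n.$$

*Proof.* Fix $\varepsilon>0$. For small $t$ and $p\in\operatorname{int}K$ near $p_0$, integration along the flow gives
$$\phi(\Psi_tp)+\phi(\Psi_{-t}p)-2\phi(p)\le(V^*+\varepsilon)t^2.$$
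By continuity this holds for all $p\in K$ near $p_0$. Take $p=Du(x_j)$ and insert
$$\phi(\Psi_{\pm t}p)\ge(x_j\pm te)\cdot\Psi_{\pm t}p-u(x_j\pm te).$$
Divide by $t^2$. Let $t\to0$, then $j\to\infty$, then $\varepsilon\to0$. ∎

Take $x_j=x_0$ and let $e$ be a large multiple of $\eta$. This shows that $A_0\eta\ne0$ when $\eta\ne0$. Hence $A_T=A_0|_T$ is positive definite on $T$.

### The sharp bound for $V^*$

Proposition 3.3 alone does not control $V$, since $A_0$ is singular. We therefore look for points at which the normal part of $\zeta$ does not contribute.

**Proposition 4.3.** $V^*\le\eta\cdot A_T^{-1}\eta+x_0\cdot\Theta(p_0)$.

*Proof.* Fix a small $\varepsilon>0$, and take $\psi$ from Lemma 3.2 with $\ell=2\sup|V|+1$. For small $\tau>0$, put $k=\tau^{-2}$ and
$$b(x)=\varepsilon\,(u(x)-\min u)+\min_y\{\psi(y)+kE_u(x,y)\}.$$
A minimizer $y$ satisfies $(L+k)Du(y)=Lp'+kDu(\frac{x+y}2)$, so $y\in\Omega$.

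Translating $x$ and $y$ together gives a function $\tilde b$ that touches $b$ from above at $x$, with
$$D\tilde b(x)=(\varepsilon+k)Du(x)-kDu\big(\tfrac{x+y}2\big).$$
If $x\in\Omega$, then (4) gives, at the translated points,
$$\Delta\tilde b\le(\varepsilon+L)M+k(\delta E_u-E_h).\tag{8}$$
So $b$ is a barrier. Taking $y=x_0$ shows that $b\le C\varepsilon$ on $F(p_0)\cap\overline\Omega$.

Choose a basis $\lambda_1,\dots,\lambda_m$ of $\mathbb R^m$ with $\lambda_i\cdot v\ge c|v|$ for $v\in\mathcal C$. Let $w_i$ be $\lambda_i\cdot\Phi$ multiplied by a fixed nonnegative cutoff in $C_c^\infty(U)$ that equals $1$ near $p_0$. The $w_i$ are nonnegative and mutually comparable on $K$. Put
$$\chi=\varepsilon\sum_i\log(1+w_i/\tau).$$

Let $x$ be the maximum point given by Lemma 4.1, let $y$ be a corresponding minimizer, and let $p=Du(x)$. Below, $c$ and $C$ are independent of $\varepsilon$ and $\tau$.

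A sequence realizing $V^*$ accumulates only in $F(p_0)\cap\overline\Omega$, and $\chi(p_0)=0$. So the maximum value is at least $V^*-C\varepsilon$. For small $\varepsilon$ this yields
$$V(x)\ge V^*-C\varepsilon,\qquad\chi(p)\le\ell,\qquad\psi(y)\le\ell,\qquad kE_u(x,y)\le\ell.$$
Thus $y\in B_\varepsilon(x_0)$, and $d:=\tau+w_1(p)$ satisfies $\tau\le d\le\tau e^{\ell/\varepsilon}$.

Let $a^2=\sum_i|A(x)Dw_i(p)|^2$. By (6),
$$\Delta[\chi(Du)](x)\le\frac{C\varepsilon}d-\frac{c\varepsilon a^2}{d^2}.$$
Combining this with (7), (8) and (P) gives
$$|\zeta|^2+\frac{\varepsilon a^2}{d^2}+k|x-y|^2\le\frac{C\varepsilon}d+C_\varepsilon,$$
with $C_\varepsilon$ independent of $\tau$. For small $\tau$ we have $C_\varepsilon\le\varepsilon/d$. Then $|x-y|^2\le C\tau$, and the arithmetic–geometric mean inequality gives $a|\zeta|\le C\sqrt\varepsilon$.

Letting $\varepsilon\to0$, with $\tau$ small for each $\varepsilon$, we obtain points of $\Omega$ such that
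$$x\to x_0,\qquad\liminf V(x)\ge V^*,\qquad a|\zeta|\to0.$$
Decompose $\zeta=\zeta'+\zeta''$ orthogonally, with $\zeta'\in\ker D\Phi(p)$. The vectors $Dw_i(p)$ form a basis of the orthogonal complement, and they converge to a basis of $T^\perp$. Hence $|A\zeta''|\le Ca|\zeta|\to0$, and so $A\zeta'\to\eta$.

By Proposition 3.3, $A\to A_0$. Since $A_T>0$, it follows that $\zeta'\to A_T^{-1}\eta$. Finally, $\Xi(p)\in\ker D\Phi(p)$, so $V(x)=\zeta'\cdot\Xi(p)+x\cdot\Theta(p)$. Passing to the limit proves the proposition. ∎

### Conclusion

Let $\xi=D\Phi(p_0)^{\mathsf T}\lambda\in N(p_0)$, and let $S_\xi$ be the quadratic form $D^2(\lambda\cdot\Phi)(p_0)$ restricted to $T$. Along the orbit of $p_0$, the function $\lambda\cdot\Phi$ is constant and $\xi\cdot\Psi_tp_0$ is maximal at $t=0$. Thus
$$\eta\cdot S_\xi\eta=-\xi\cdot\Theta(p_0)\ge0.$$
Define
$$A_\xi=(A_T^{-1}+S_\xi)^{-1}\ \text{ on }T,\qquad A_\xi=0\ \text{ on }T^\perp.$$
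This will be the Hessian at $x_0+\xi$. It extends Safdari's formula along characteristics [Sa1] to faces of any codimension.

**Lower bound.** Combine Lemma 4.2 with Proposition 4.3 and maximize over $\eta\in T$. This shows that
$$\bar A\ge A_\xi\quad\text{for every limit }\bar A\text{ of }A(x_j)\text{ with }\mathcal D\ni x_j\to x_0+\xi.\tag{9}$$

**Upper bound.** Let $y\in\Sigma$ with $p=Du(y)\in U$. Let $x=y+D\Phi(p)^{\mathsf T}\mu$, where $\mu\in N_{\mathcal C}(\Phi(p))$. For $\varepsilon>0$ put
$$R=(A(y)+\varepsilon I)^{-1}+D^2(\mu\cdot\Phi)(p).$$
For small $v$ with $p+v\in K$, the second-order expansion of $u$ at $y$ gives
$$\phi(p+v)-\phi(p)-y\cdot v\ge\tfrac12v\cdot(A(y)+\varepsilon I)^{-1}v.$$
Also $\mu\cdot(\Phi(p+v)-\Phi(p))\le0$. Together these imply
$$\phi(p+v)-\phi(p)-x\cdot v\ge\tfrac12v\cdot Rv-o(|v|^2).$$
Take $v=Du(x+z)-p=O(|z|)$. If $R>0$, we obtain
$$u(x+z)-u(x)-p\cdot z\le z\cdot v-\tfrac12v\cdot Rv+o(|z|^2)\le\tfrac12z\cdot R^{-1}z+o(|z|^2).\tag{10}$$

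For $y=x_0$ and $\mu=\lambda$, write $R=R_\varepsilon$. Its $T$-block tends to $A_T^{-1}+S_\xi$, its $T^\perp$-block is $\varepsilon^{-1}I+O(1)$, and its other blocks are bounded. Hence $R_\varepsilon>0$ for small $\varepsilon$, and $R_\varepsilon^{-1}\to A_\xi$.

**Every free boundary point is a base point.** By (10) and the subsolution property,
$$G(\xi):=\operatorname{tr}A_\xi-f(x_0+\xi)\ge0\quad\text{on }N(p_0).$$
The function $G$ is strictly convex. Indeed, $S_\xi$ is linear in $\xi$, the trace of the inverse is convex, $u$ is affine on $F(p_0)$, and $h$ is strictly convex. Since $G(0)=0$, we get $G(\xi)>2G(\xi/2)\ge0$ for $\xi\ne0$.

If $x_0+\xi\in\overline\Omega$, then (9) with $x_j\in\Omega$ gives $G(\xi)\le0$, so $\xi=0$. As $p_0$ was arbitrary, $\Sigma=\overline\Omega$. Thus $Du:\overline\Omega\to K$ is a continuous bijection of compact sets, and $Y$ is continuous.

**Continuity of the Hessian.** Let $\mathcal D\ni x_j\to x_0+\xi$ with $A(x_j)\to\bar A$. Then $y_j=Y(Du(x_j))\to x_0$, so $A(y_j)\to A_0$, and the corresponding $\mu_j$ tend to $\lambda$. By (10), $\bar A\le R_\varepsilon^{-1}$ for all small $\varepsilon$. With (9), this gives $\bar A=A_\xi$.

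So $A|_{\mathcal D}$ has a limit at every point of $\mathbb R^n$. Since $Du$ is Lipschitz, $u\in C^2(\mathbb R^n)$. ∎

## 5. Proof of Theorem A

The key estimate is independent of (1). Its proof is in the spirit of Modica's gradient bound [Mod].

**Lemma 5.1.** *Let $\Omega\subset\mathbb R^n$ be any bounded open set. Let $w\in C^3(\Omega)\cap C(\overline\Omega)$ be positive in $\Omega$ and zero on $\partial\Omega$. Suppose that $\Delta w$ and $|Dw|^2/w$ are bounded, and that $\Delta^2w\le C_1$ in distributions in $\Omega$, where $C_1\ge0$. Then*
$$\Delta\sqrt{2w}\ge-a\quad\text{in }\Omega,\qquad a=\sqrt{nC_1/(n+2)}.$$

*Proof.* Put $s=\sqrt{2w}$ and
$$R=-s\Delta s=|Ds|^2-\Delta w.$$
Then $R$ is bounded and $C^1$. Bochner's identity, $|D^2s|^2\ge(\Delta s)^2/n$ and $\Delta s=-R/s$ give
$$\Delta R\ge s^{-2}\Big(\frac2nR^2-2s\,Ds\cdot DR+2R|Ds|^2\Big)-C_1.$$

Suppose that $R-as=2m>0$ at some point. For $\varepsilon>0$, the function $R-as+\varepsilon\log s$ has an interior maximum. For small $\varepsilon$, we have $R-as\ge m$ there. At that point $DR=(a-\varepsilon/s)Ds$, so (P) gives
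$$0\ge\frac2nR^2+asR-C_1s^2-\varepsilon R+\big(2(R-as)+\varepsilon\big)|Ds|^2.$$
The first three terms add up to
$$(R-as)\Big(\frac2nR+\frac{n+2}nas\Big)\ge\frac{2m}nR.$$
This is a contradiction when $\varepsilon<2m/n$. Hence $R\le as$. ∎

Now let $K$ be as in Theorem A. Choose a smooth function $H$ near $K$ with $D^2H>0$, $H<0$ in $\operatorname{int}K$, and $H=\gamma^2-1$ near $\partial K$. A regularized maximum of $\gamma^2-1$ and $\varepsilon|p|^2-\frac12$ will do. Put
$$w=-H(Du),\qquad\nu=DH(Du),\qquad Q=D^2H(Du),\qquad d=\operatorname{dist}(\cdot,\partial\Omega).$$
By Theorem B, $w\in C^1(\mathbb R^n)$. It is positive in $\Omega$, and $w=|Dw|=0$ elsewhere. In $\Omega$,
$$Dw=-A\nu,\qquad D^2w=-(\nu\cdot D)A-AQA,\qquad q:=\Delta w=-\nu\cdot Df-\operatorname{tr}(AQA).\tag{11}$$
In particular $q$ is bounded.

### Step 1. First bounds for $w$

For $x\in\Omega$ and $r\le d(x)$, let $\tilde w\ge0$ be the harmonic replacement of $w$ in $B_r(x)$. Then
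$$|w(y)-\tilde w(y)|\le C(r^2-|y-x|^2),\qquad\tilde w(y)\ge c\,\tilde w(x)\,\frac{r-|y-x|}r,$$
the second bound by Poisson's formula.

Take $r=d(x)$ and approach a nearest free boundary point radially. Since $Dw=0$ there, we get $w\le Cd^2$. Next take $r=c\sqrt{w(x)}\le d(x)$. The gradient estimates for $\tilde w$ and $w-\tilde w$ give
$$|Dw(x)|\le C\big(w(x)/r+r\big)\le C\sqrt{w(x)}.$$

Interior estimates for $\Delta A=D^2f$ give $|DA|\le C/d$, and hence $|Dq|\le C/d$. Schauder estimates in $B_{d/2}(x)$ then give $|D^2w|\le C$. Therefore
$$w\in C^{1,1}(\mathbb R^n),\qquad\Delta w=q\,1_{\{w>0\}}.\tag{12}$$

### Step 2. Nondegeneracy and a Lipschitz free boundary

By (6) and $h\in C^{2,1}_{\rm loc}$, the functions $\nu$, $Q$ and $Df$ have bounded gradients and Laplacians in $\Omega$. Also $A$ and $\Delta A$ are bounded. Since $Q\ge cI$,
$$\Delta q\le-2\sum_i\operatorname{tr}(\partial_iA\,Q\,\partial_iA)+C|DA|+C\le C.$$
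Lemma 5.1 now shows that $s=\sqrt{2w}$ satisfies $\Delta s\ge-C$.

For a unit vector $e$, we have $(\delta-\Delta)u_{ee}=h_{ee}\ge c$, whereas $(\delta-\Delta)s\le C$. On $\partial\Omega$ we have $u_{ee}\ge0=s$. The maximum principle gives
$$D^2u\ge c\,s\,I\quad\text{in }\Omega.$$
Consequently, in a collar $\{0<s<s_0\}$,
$$-\nu\cdot Ds=\frac{\nu\cdot A\nu}s\ge c,\qquad|Ds|\le C,\qquad q=|Ds|^2+s\Delta s\ge c.\tag{13}$$

Near any $x_0\in\partial\Omega$, the Lipschitz function $s$ is thus nonincreasing in an open cone of directions around $\nu(x_0)$. So $\Omega$ is locally a Lipschitz subgraph in the direction $\nu(x_0)$.

Following the flow of $\nu$ to the boundary gives $d\le Cs$, so $d$ and $s$ are comparable. The flow line $x(t)$ of $-\nu$ starting at $x$ leaves the collar in bounded time. Until then,
$$d(x(t))\ge c\,(d(x)+t).\tag{14}$$

### Step 3. Recovering a gradient from its transversal component

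**Lemma 5.2.** *Suppose $v$, $\Delta v$ and $\nu\cdot Dv$ are bounded in $\Omega$. Then $|Dv|\le C(1+|\log d|)$. If moreover $\nu\cdot Dv\in C^\alpha(\overline\Omega)$ with $0<\alpha<1$, then $v\in C^{1,\alpha}(\overline\Omega)$.*

*Proof.* The Newtonian potential of $1_\Omega\Delta v$ is $C^{1,\alpha}$. After subtracting it, we may assume that $v$ is harmonic. Then $|Dv|\le C/d$.

Fix $x$, and consider the harmonic function $y\mapsto\nu(x)\cdot Dv(y)$ in $B_{d(x)/2}(x)$. It is uniformly bounded, because $\nu$ is Lipschitz. Thus $|(\nu\cdot D)Dv|\le C/d$ at $x$. Integrating along the flow, using (14), proves the first claim.

Under the second hypothesis, the same harmonic function has oscillation at most
$$Cd^\alpha+Cd(1+|\log d|)\le Cd^\alpha.$$
Hence $|(\nu\cdot D)D^2v|\le Cd^{\alpha-2}$. Integration gives $|D^2v|\le Cd^{\alpha-1}$. In a Lipschitz domain this implies $Dv\in C^\alpha(\overline\Omega)$. ∎

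### Step 4. Higher regularity

We use two classical results for nonnegative solutions of (12) with $q>0$ near the free boundary.

- **(O1)** [Ca, Bl] If $q$ is Hölder continuous and $\{w=0\}$ has positive density at a free boundary point, then the free boundary is $C^{1,\beta}$ near that point, for some $\beta>0$.
- **(O2)** [KN] If $\partial\Omega\in C^1$, $w\in C^2(\overline\Omega)$ and $q\in C^{j,\alpha}$ with $j\ge1$ and $0<\alpha<1$, then $\partial\Omega\in C^{j+1,\alpha}$.

When applying them, we extend $q$ across the Lipschitz boundary with the same regularity.

By (11) and Step 1, $(\nu\cdot D)A$ is bounded. The logarithmic bound in Lemma 5.2 gives $A,q\in C^\alpha(\overline\Omega)$ for all $\alpha<1$. By Step 2 and (O1), $\partial\Omega\in C^{1,\beta}$ for some $\beta\in(0,1)$.

Each derivative $w_e$ vanishes on $\partial\Omega$ and solves $\Delta w_e=\operatorname{div}(qe)$. By the $C^{1,\beta}$ theory of the Dirichlet problem [GT, Theorem 8.34], $w\in C^{2,\beta}(\overline\Omega)$. Now (11) and Lemma 5.2 give $u\in C^{3,\beta}(\overline\Omega)$. Thus $q\in C^{1,\beta}(\overline\Omega)$, and $\partial\Omega\in C^{2,\beta}$ by (O2).

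We can now repeat the last paragraph with any $\alpha<1$ in place of $\beta$. This gives
$$u\in C^{3,\alpha}(\overline\Omega),\qquad\partial\Omega\in C^{2,\alpha}.$$

Inductively, let $j\ge3$, and suppose $h\in C^{j,\alpha}_{\rm loc}$, $u\in C^{j,\alpha}(\overline\Omega)$ and $\partial\Omega\in C^{j-1,\alpha}$. Then $q\in C^{j-2,\alpha}(\overline\Omega)$, and Schauder estimates for $w_e$ give $w\in C^{j,\alpha}(\overline\Omega)$. Differentiating $w=-H(Du)$ a total of $j$ times shows that $(\nu\cdot D)D^ju\in C^\alpha(\overline\Omega)$. Lemma 5.2 gives $u\in C^{j+1,\alpha}(\overline\Omega)$, and (O2) gives $\partial\Omega\in C^{j,\alpha}$.

By Step 2, $\nu$ is transversal to $\partial\Omega$. By Section 4, $\ker A=\mathbb R\nu$ on $\partial\Omega$. Hence the homeomorphism $Du:\partial\Omega\to\partial K$ is a diffeomorphism.

### Step 5. The exterior

By Theorems B and C, the map $(y,t)\mapsto y+t\nu(y)$ is a bijection from $\partial\Omega\times[0,\infty)$ onto $\mathbb R^n\setminus\Omega$. Moreover $Du(y+t\nu(y))=Du(y)$. Since $A\nu=0$ on $\partial\Omega$, the differential of this map is
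$$(\dot y,\dot t)\mapsto(I+tQA)(\dot y+\dot t\,\nu).$$
It is invertible, because $\nu$ is transversal and $QA$ has nonnegative eigenvalues. So the map is a $C^{2,\alpha}$ diffeomorphism, and $u$ is locally $C^{3,\alpha}$ in the closed exterior. Together with $u\in C^2(\mathbb R^n)$ and Step 4, this gives $u\in C^{2,1}_{\rm loc}$.

In the exterior, differentiating $H(Du)=0$ twice gives $\nu\cdot D\Delta u=-\operatorname{tr}(AQA)$. So the exterior limit of $\nu\cdot Dg$ on $\partial\Omega$ is $q>0$. The interior limit is $0$. Thus $D^3u$ jumps at every free boundary point.

### Step 6. Analyticity

We use the hodograph method of [KN, KNS]. Let $h$ and $\partial K$ be analytic. By Step 4, $u$ is $C^\infty$ on $\overline\Omega$ and $\partial\Omega$ is $C^\infty$.

Place a free boundary point at $0$, with inner normal $e_n$. Set $v=w_n$ and $\mathbf U=(u,Du,D^2u)$. Near $0$, the quantities $\nu,Q,q$ are analytic functions of $(x,\mathbf U)$. In $\Omega$,
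$$\Delta\mathbf U=\delta\mathbf U-(h,Dh,D^2h),\qquad\Delta v=\partial_n[q(x,\mathbf U)].$$
On $\partial\Omega$ we have $v=0$ and $D^2w=q\,\mathbf n\otimes\mathbf n=Dv\otimes Dv/v_n$, where $\mathbf n$ is the unit normal. With (11), this gives the boundary conditions
$$|Dv|^2=qv_n,\qquad(\nu\cdot D)\mathbf U=\Big(\nu\cdot Du,\ A\nu,\ -AQA-\frac{Dv\otimes Dv}{v_n}\Big).$$
The last right side is an analytic function of $\mathbf U$ and $Dv$.

Since $Dv(0)=q(0)e_n\ne0$, we may use $y=(x',v(x))$ as coordinates. Write $x_n=Z(y)$. Then
$$\Delta_x=a_{ij}\partial_{y_i}\partial_{y_j}+(\Delta v)\partial_{y_n},\qquad a_{ij}=D_xy_i\cdot D_xy_j.$$
The matrix $(a_{ij})$ is positive definite and analytic in $DZ$. Substitute the equation for $\Delta v$ and use $\Delta_xZ=0$. We find that $(Z,\mathbf U)$ solves an analytic quasilinear system in $\{y_n>0\}$, with diagonal principal part $a_{ij}\partial_i\partial_j$.

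The first boundary condition becomes $1+|D'Z|^2=qZ_n$. Since $D'Z(0)=0$, the principal part of its linearization at $0$ is the Neumann condition for $Z$. The remaining conditions are real oblique derivative conditions for the components of $\mathbf U$, coupled at first order only to $Z$. They are nontangential because $\nu\cdot Dv\ne0$.

The linearized boundary system is therefore triangular, and it satisfies the complementing condition. By Morrey's theorem [Mor, Chapter 6], smooth solutions of analytic elliptic systems with analytic complementing boundary conditions are analytic up to a flat boundary. Hence $\partial\Omega=\{x_n=Z(x',0)\}$ is analytic. This completes the proof of Theorem A. ∎

## 6. Two consequences

Let $\delta>0$ and $cI\le D^2h\le CI$, and let $W$ be a Brownian motion. A control is an adapted right-continuous process $\Lambda$ of locally bounded variation, with $\Lambda_{0-}=0$. Put
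$$X_t=x+\sqrt2\,W_t-\Lambda_t,\qquad\mathcal J(\Lambda)=\mathbb E\int_{[0,\infty)}e^{-\delta t}\big[h(X_t)\,dt+\sigma(d\Lambda_t)\big].$$
The value function $u(x)=\inf\mathcal J$ is convex and bounded below, and it is a viscosity solution of (1) [FS, Chapter VIII].

An optimal control exists and is unique (compare [MT]). Indeed, uniform convexity makes every minimizing sequence Cauchy in $L^2(e^{-\delta t}dt\otimes\mathbb P)$, and $\mathcal J$ is lower semicontinuous.

**Corollary 6.1.** *Let $K$ be reducible. The optimal control is the unique control such that:*

- *$X_0=Y(Du(x))$;*
- *$X$ is continuous on $[0,\infty)$ and stays in $\overline\Omega$;*
- *$d\Lambda/d|\Lambda|\in N(Du(X_t))$ for $d|\Lambda|$-a.e. $t>0$.*

*In particular, this Skorokhod problem has a unique strong solution, even when $K$ is a polytope.*

*Proof.* Since $u\in C^2$, Itô's formula gives, for every control of finite cost,
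$$\begin{aligned}\mathcal J(\Lambda)-u(x)={}&\mathbb E\int e^{-\delta t}g(X_t)\,dt+\mathbb E\int e^{-\delta t}\big[\sigma(d\Lambda^c_t)-Du(X_t)\cdot d\Lambda^c_t\big]\\&+\mathbb E\sum_{t\ge0}e^{-\delta t}\big[\sigma(X_{t-}-X_t)-u(X_{t-})+u(X_t)\big].\end{aligned}$$
Here $\Lambda^c$ is the continuous part of $\Lambda$. All three terms are nonnegative, so they vanish for the optimal control.

We have $\{g=0\}=\Sigma=\overline\Omega$. The first term and right-continuity therefore give $X_t\in\overline\Omega$ for all $t\ge0$. For $t>0$, the left limit $X_{t-}$ is then a base point, so the third term excludes jumps. At $t=0$ it gives $X_0=Y(Du(x))$. The second term gives the direction of reflection.

Conversely, if the three properties hold, then $X$ is bounded. Itô's formula on $[0,T]$, with $T\to\infty$, gives $\mathcal J(\Lambda)=u(x)$. So $\Lambda$ is the optimal control. ∎

Hynd [H2] asked whether ergodic solutions are unique up to a constant. Lemma 3.1 answers this for convex solutions under our hypotheses.

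**Corollary 6.2.** *Let $\delta=0$ and let $K$ be arbitrary. Any two solutions $u,v$ differ by a constant.*

*Proof.* Let $\Omega$ be the no-action region of $u$. Take $\rho$ from Lemma 3.1 with $D\rho\in\operatorname{int}K$ and $\omega>\max(-h)$.

For $0<t<1$, the function $(1-t)v-u+t\rho$ attains its maximum, by Lemma 2.1(2). At that point $Du=(1-t)Dv+tD\rho\in\operatorname{int}K$. Then (P) gives $\Delta\rho\le-h$, so the point lies in $\Omega'$.

Letting $t\to0$, we see that $v-u$ attains its maximum in $\Omega$. It is subharmonic in this connected set, hence constant there. So the Legendre transforms of $u$ and $v$ differ by a constant on $\operatorname{int}K$, and the claim follows. ∎
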